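\documentclass[12pt,a4paper]{article}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbf M}
\newcommand{\K}{\mathcal K}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\wl}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\begin{document}
\title{Global-in-time smooth solutions with arbitrary data\\
for Kolmogorov's two-equation model\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
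\maketitle

{\small\noindent\textbf{Abstract.}
We study Kolmogorov's model for the mean velocity $u$, the frequency $\omega$ and the turbulent kinetic energy $k$ on a three-dimensional torus. We prove that there is an absolute constant $\delta>0$ with the following property. If the diffusion constants of $u$ and $\omega$ are at most $\delta$ times that of $k$, then all smooth data with $\omega,k>0$ and all smooth forces produce a unique global smooth solution. Neither the size nor the oscillation of any of the data is restricted.

The proof combines two blow-up arguments. The first shows that $\omega$ stays H\"older continuous, however large $\max\omega/\min\omega$ is. The second leads to a Stokes system with a quasi-static viscosity. For this system we find that second differences of the velocity decay in $L^2$, which yields a Liouville theorem.}

\section{Introduction}\label{s1}

Kolmogorov's model of 1942 \cite{Kol} describes a turbulent incompressible flow by the system
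\begin{subequations}\label{K}
\begin{align}
\partial_tu+(u\cdot\nabla)u+\nabla p&=\nu_0\diver\Big(\frac k\omega Du\Big)+f,\qquad \diver u=0,\\
\partial_t\omega+u\cdot\nabla\omega&=\nu_1\diver\Big(\frac k\omega\nabla\omega\Big)-\alpha_1\omega^2,\\
\partial_tk+u\cdot\nabla k&=\nu_2\diver\Big(\frac k\omega\nabla k\Big)+\nu_0\frac k\omega|Du|^2-\alpha_2k\omega .
\end{align}
\end{subequations}
Here $u$ and $p$ are the mean velocity and pressure, $Du$ is the symmetric gradient, $\omega>0$ is a frequency and $k>0$ is the turbulent kinetic energy. The closure constants $\nu_i,\alpha_i$ are positive. We work on a torus $\mathbb T^3$ of arbitrary side length.

Global weak solutions were constructed by Mielke and Naumann \cite{MN} and, in bounded domains, by Bul\'\i\v cek and M\'alek \cite{BM}. Since the production term is only known to be integrable, the equation for $k$ in \cite{MN} contains a defect measure. Regular solutions are known to exist for short times \cite{KK1,Kos,CFS}, and for all times under a smallness condition on the data \cite{KK2}. If $k$ is allowed to vanish, singularities can form in a one-dimensional version of the model \cite{FG}.

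These works leave a basic question open. Strain produces $k$, and $k$ raises the viscosity. Is this feedback strong enough to keep the mean flow regular? For constant viscosity, blow-up under a smooth force has recently been announced; see \cite{LR} and the references there. The energy of \eqref{K} is supercritical, and no maximum principle is available for $u$.

We give an affirmative answer whenever $\max\{\nu_0,\nu_1\}\le\delta\nu_2$, where $\delta$ is an absolute constant (Theorem~\ref{main}). This is a condition on the model and not on the flow. To our knowledge, global regularity of \eqref{K} for unrestricted smooth positive data was not known for any choice of the constants. The main points are as follows.
\begin{itemize}
\item[$1^\circ$] The equation for $\log k$ shows that convection is negligible on small scales. Hence positivity of $k$ spreads as it does for the porous medium equation (Section~\ref{s5.1}).
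\item[$2^\circ$] If $\nu_1/\nu_2$ is small, then $\omega$ stays H\"older continuous (Section~\ref{s5.2}). The difficulty is that the threshold must not depend on $\max\omega/\min\omega$. We show that extreme values of $\omega$ can reach small scales only through regions in which $\omega$ is constant. In such regions the growth rates are absolute.
\item[$3^\circ$] If $\nu_0/\nu_2\to0$, then a singularity of $u$ produces an ancient Stokes flow whose viscosity is a superposition of solutions of $-\Delta\kappa^2=2\lambda\kappa|Du|^2$ (Sections~\ref{s5.3} and \ref{s5.4}).
\item[$4^\circ$] Such flows satisfy an $H^2$ estimate, although the viscosity has no regularity in time. This estimate is subcritical in three dimensions and excludes the singularity (Section~\ref{s3}).
\end{itemize}

Several tools are borrowed. The pointwise bounds and the scaling laws are those of \cite{MN}, and concave test functions for $k$ go back to \cite{BG}. The derivation of H\"older estimates from Liouville theorems follows Simon \cite{Sim}. Lemma~\ref{local} is a version with drift of the expansion of positivity in \cite{DGV}. Its proof uses their logarithmic time and the Modica--Mortola inequality \cite{Mod}. Inequality \eqref{DS} rests on the identity of Brezis--Oswald and D\'\i az--Sa\'a \cite{BO,DS}.

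The constant $\delta$ is obtained by compactness and is not explicit. The theorem does not decide the case $\nu_0=\nu_1=\nu_2$, and it does not cover data for which $k$ vanishes.

\section{Basic bounds and scaling}\label{s2}

Replacing $\omega$ by $\omega/\nu_2$, we may assume $\nu_2=1$. We then write $P=\nu_0$ and $\mu=k/\omega$. Functions on $\mathbb T^3$ are extended periodically, and $\jx=(1+|x|^2)^{1/2}$.

Smooth positive data have a unique local smooth solution. Its lifespan is bounded below in terms of the $H^2$ norm of the data and their pointwise bounds; see \cite[Thm.\,1]{KK1} and \cite{Kos,CFS}. These papers take $f=0$, but a smooth force only adds a harmless term to their energy estimates. Consider a smooth solution on $[0,T[$ with $T<\infty$. The comparison principle and the energy identities give, as in \cite{MN},
\begin{equation}\label{basic}
0<\omega_-\le\omega\le\omega_+,\quad k\ge k_->0,\quad
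\sup_t\int(|u|^2+k)+\iint\mu(|Du|^2+|\nabla\omega|^2)<\infty .
\end{equation}
We take $\omega_-\le1\le\omega_+$. By the \emph{data} we mean the initial values, $f$, $T$, the torus and the closure constants. We often measure $k$ by its quantiles
\[
q_\eps(x,d,t)=\inf\big\{m:\ |\{k(t)>m\}\cap B_d(x)|\le\eps|B_d|\big\}\le C\eps^{-1}(1+d^{-3}).
\]
Larger values are controlled by the Sobolev--Poincar\'e inequality in the form
\begin{equation}\label{SP}
\int_{B_R}g^2\le C\eps^{2/3}R^2\int_{B_R}|\nabla g|^2\quad\text{if }|\{g\ne0\}\cap B_R|\le\eps|B_R|,\ \eps\le\tfrac12 .
\end{equation}

Fix a point $(x_0,t_0)$, a length $r$, a level $\ell_0\ge k_-$, a frequency $\bar\omega\in[\omega_-,\omega_+]$ and a velocity $\gamma$. To \emph{rescale} means to move $(x_0,t_0)$ to the origin and to measure $x$, $t$ and $k$ in the units $r$, $\vartheta=r^2\bar\omega/\ell_0$ and $\ell_0$. Put
\[
v=u/\gamma,\quad b=\vartheta u/r,\quad a=\bar\omega/\omega,\quad\lambda=P\gamma^2/\ell_0,\quad V=|Dv|^2,\quad D_t=\partial_t+b\cdot\nabla .
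\]
The system becomes
\begin{equation}\label{scaled}
\begin{gathered}
D_tv+\nabla p=P\diver(akDv)+\vartheta f/\gamma,\qquad
D_t\omega=\nu_1\diver(ak\nabla\omega)+O(r^2),\\
D_tk=\diver(ak\nabla k)+\lambda akV+O(r^2)k .
\end{gathered}
\end{equation}
If $\Psi'(k)=k\Phi'(k)$, then
\begin{equation}\label{ren}
D_t\Phi(k)=\diver(a\nabla\Psi(k))-\Phi''(k)\,ak|\nabla k|^2+k\Phi'(k)\big(\lambda aV+O(r^2)\big).
\end{equation}
For small $P$, the energy $k$ adjusts much faster than $v$. This suggests the limit problem of the next section.

\section{Quasi-static flows and a Liouville theorem}\label{s3}

Let $\kappa>0$ on $\R^3$ be such that $\kappa^2$ is superharmonic and $\fint_{B_1}\kappa=1$. Then $\kappa$ is superharmonic as well. It dominates its radial averages, so it is an $A_1$ weight with an absolute constant, and the Calder\'on--Zygmund and Korn inequalities hold in $L^2(\kappa\dd x)$. The weak Harnack inequality and the monotonicity of the averages give
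\begin{equation}\label{sh}
\kappa\ge c\ \text{ in }B_9,\qquad\|\kappa\|_{L^5(B_9)}\le C,\qquad cR^{-1/2}\le\fint_{B_R}\kappa\le1\quad(R\ge1).
\end{equation}
From now on $\alpha=1/30$, and $\phi_0=c\jx^{-4}$ with $\int\phi_0=1$.

\begin{definition}\label{def}
A pair $(v,\K)$ on $\R^3\times J$ is a \emph{Stokes flow} if the following conditions hold.
\begin{itemize}
\item $v$ is continuous and solenoidal, and $|v(x,\tau)-v(y,\tau)|\le|x-y|^\alpha$.
\item For a.a.\ $\tau$, $\K(\tau)>0$ has superharmonic square, and $\fint_{B_1}\K(\tau)$ lies between two positive constants.
\item $\phi_0\K|Dv|^2$ is integrable over bounded time intervals, and $\partial_\tau v=\diver(\K Dv)$ holds against solenoidal test fields of compact support.
\end{itemize}
A function $\kappa>0$ is a \emph{profile} for $v(\tau)$ if, with $V=|Dv(\tau)|^2$ and some $\lambda\ge0$,
\begin{equation}\label{prof}
-\Delta\kappa^2=2\lambda\kappa V,\qquad-\Delta\kappa\ge\lambda V+|\nabla\kappa|^2/\kappa\qquad\text{in }\mathcal D'(\R^3).
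\end{equation}
The flow is \emph{quasi-static} if, for a.a.\ $\tau$, $\K(\tau)$ is the integral of a measurable family of profiles for $v(\tau)$ with respect to a positive measure.
\end{definition}

Positive multiples of profiles are profiles. Testing the second relation in \eqref{prof} with $h^2$ gives the Hardy inequality
\begin{equation}\label{hardy}
\lambda\int Vh^2\le\int\kappa|\nabla h|^2 .
\end{equation}

To localize the energy, put $w=v-\int v\phi_0$ and let $\mathbb P$ be the Leray projection. Then
\[
\nabla\mathbb P(\phi_0w)=\phi_0\nabla v+\mathcal R,\qquad
\mathcal R=w\otimes\nabla\phi_0-\nabla^2\Delta^{-1}(w\cdot\nabla\phi_0).
\]
The moments of order $0$ and $1$ of $w\cdot\nabla\phi_0=\diver(\phi_0w)$ vanish. Hence, for any $\alpha'>0$,
\begin{equation}\label{R}
|\mathcal R|\le C\jx^{-5+1/25}\quad\text{if }\ |v(x)-v(y)|\le\jx^{1/25}\Big(\frac{|x-y|}\jx\Big)^{\alpha'}\text{ for }|x-y|\le\jx .
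\end{equation}

\begin{lemma}\label{energy}
Every Stokes flow satisfies
\begin{equation}\label{EI}
\frac12\frac{\mathrm d}{\mathrm d\tau}\int\phi_0|w|^2+\int\phi_0\K|Dv|^2=-\int\K Dv:\mathcal R .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{sh}, $\K|Dv|\jx^{-4+1/25}$ is integrable. So the equation extends to smooth solenoidal test fields which, together with their gradients, are $O(\jx^{-4+1/25})$. Mollify it with a radial kernel and test with $\mathbb P(\phi_0w_\eps)$. Mollification does not increase $\K$, so $Dv_\eps\to Dv$ in $L^2(\phi_0\K\dd x\dd\tau)$ and we can pass to the limit.
\end{proof}

\begin{theorem}[Liouville theorem]\label{liou}
If $(v,\K)$ is a quasi-static Stokes flow on $\R^3\times{]{-}\infty,0]}$, then $v(\cdot,0)$ is constant.
\end{theorem}
\begin{proof}
It suffices to prove $\|\Delta v(0)\|_{L^2(B_1)}\le C$ with an absolute constant. Indeed, $R^{-\alpha}v(Rx,\tau)$ is again a quasi-static flow. Hence $\int_{B_R}|\Delta v(0)|^2\le CR^{2\alpha-1}\to0$, and $v(0)$ is harmonic with sublinear growth.

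Change time so that $\fint_{B_1}\K=1$. Then $\K(\tau)$ is a probability average of profiles satisfying \eqref{sh}. By \eqref{R} and \eqref{EI},
\begin{equation}\label{E0}
\int_{-6}^0\int\phi_0\K V\le C .
\end{equation}

\step{Step 1. Inequalities for one profile:}
Let $0<r<1$. Let $\M$ be the average over $y$ with a smooth radial probability density scaled to $B_r$. Write $\delta F=F(\cdot+y)-F$, $TF=\M F(\cdot+y)$ and $\operatorname{Var}F=T|F|^2-|TF|^2$. Put
\[
S=Dv,\quad\sigma=\kappa S,\quad m=T\kappa,\quad g=\kappa-m\ge0,\quad\kappa^y=\kappa+\tfrac12\delta\kappa,\quad\bar\kappa=\tfrac12(\kappa+m).
\]
Since $T\kappa^2\le\kappa^2$,
\begin{equation}\label{var}
\operatorname{Var}\kappa\le2\bar\kappa g,\qquad\M|\delta\kappa|^2\le2\kappa g .
\end{equation}
For a tensor field $F$ define
\[
d_F=F-TF,\quad W_F=T(\kappa F)-mTF,\quad E_F=-\M(\kappa^y\delta F)=\bar\kappa d_F-\tfrac12W_F .
\]
We omit the index when $F=S$. By \eqref{var}, $|W_F|^2\le2\bar\kappa g\operatorname{Var}F$. Moreover,
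\[
\sigma-T\sigma=\bar\kappa d+\tfrac12g(S+TS)-W=2E-\kappa d+gS .
\]
This gives the pointwise inequality
\begin{equation}\label{key}
\begin{aligned}
(\sigma-T\sigma):d&=\bar\kappa|d|^2-W:d+\tfrac12g\operatorname{Var}S+\tfrac12g(V-TV)\\
&\ge|E|^2/\bar\kappa+\tfrac12g(V-TV).
\end{aligned}
\end{equation}
If $\lambda=0$, then $\kappa$ is constant and all terms containing $g$ are absent. Let $\lambda>0$. By convexity, $\lambda TV\le-\Delta m-|\nabla m|^2/m$. Write $g(V-TV)=\kappa V-mV-gTV$, and use \eqref{prof} for the first two terms. We obtain
\begin{equation}\label{DS}
\lambda g(V-TV)\ge Q-\tfrac12\Delta g^2,\qquad Q=\kappa m\,|\nabla\log(\kappa/m)|^2 .
\end{equation}

Next, $E$ controls $d$. Let $F$ have compact support. Summation by parts and the inequality $2H:(1-T)H\ge(1-T)|H|^2$ give
\[
\int E_F:d_F=\tfrac12\M\!\int\kappa^y\,\delta F:(1-T)\delta F\ge\tfrac14\int g\,\M|\delta F|^2\ge\tfrac18\int|W_F|^2/\bar\kappa .
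\]
Inserting $W_F=2(\bar\kappa d_F-E_F)$ yields $\int\bar\kappa|d_F|^2\le16\int|E_F|^2/\bar\kappa$. Take $F=\zeta S$ with $\zeta\in C_c^\infty(B_2)$. By \eqref{var}, $|E_\zeta|\le C(r^2\kappa+r\sqrt{\kappa g})$. Thus
\begin{equation}\label{coer}
\int\zeta^2\kappa|d|^2\le C\int\zeta^2\frac{|E|^2}{\bar\kappa}+C_\zeta\int_{B_3}(r^2e_1+r^4\kappa V),\qquad e_1:=\M(\kappa^y|\delta S|^2)+gV .
\end{equation}

\step{Step 2. Estimates for $g$:}
Put $I_j=\lambda\int\kappa V\jx^{-j}$ and $\kappa_0^2=\fint_{B_9}\kappa^2$. The Riesz representation of $\kappa^2$ gives $I_1\le C$ and $\|\kappa^2-\kappa_0^2\|_{L^2(B_9)}\le CI_2$. Apply $-\Delta$ to $2\kappa_0\kappa=\kappa^2+\kappa_0^2-(\kappa-\kappa_0)^2$ and test with a cutoff. This shows $(-\Delta\kappa)(B_4)\le C(I_4+I_2^2)$. The square of the right-hand side is at most $CI_4$, because $I_2^3\le I_1^2I_4$. Now $g$ is the convolution of $-\Delta\kappa$ with a nonnegative $L^2$ kernel of mass $Cr^2$ supported in $B_r$. Hence
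\begin{equation}\label{g1}
\lambda^{-1}\|g\|_{L^1(B_3)}^2\le Cr^4\int\phi_0\kappa V,\qquad\lambda^{-1}\|g\|_{L^2(B_3)}^2\le C_r\int\phi_0\kappa V .
\end{equation}
The function $h=\sqrt{\kappa/m}-1$ satisfies $Q=4m^2|\nabla h|^2$ and $2mh\le g\le2\kappa h$. Thus $\|g\|_{L^{30/11}}\le C\|h\|_{L^6}$. By Sobolev's inequality and interpolation, for $1\le\rho\le2$,
\begin{equation}\label{g2}
\int_{B_\rho}g^2\le\eps\int_{B_\rho}Q+C\eps^{-C}\|g\|_{L^1(B_3)}^2 .
\end{equation}

\step{Step 3. First differences:}
Let $1\le\rho<\rho'\le6$. Choose cutoffs $\zeta,\chi\in C_c^\infty(B_{\rho'})$ with $\zeta=1$ on $B_\rho$ and $\chi=1$ near $\operatorname{supp}\zeta$. Let $C'$ denote constants that grow at most polynomially in $(\rho'-\rho)^{-1}$ and $\eps^{-1}$. Let $(z,\Sigma)$ arise from $(v,\K S)$ by applying $\delta$ (case $j=1$) or $1-T$ (case $j=2$). Testing with $\mathbb P(\zeta^2z)$ as in Lemma~\ref{energy} gives
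\begin{equation}\label{diff}
\frac12\frac{\mathrm d}{\mathrm d\tau}\int\zeta^2|z|^2+\int\zeta^2\Sigma:Dz=-\int\Sigma:G,\qquad G=z\otimes\nabla\zeta^2-\nabla^2\Delta^{-1}(z\cdot\nabla\zeta^2).
\end{equation}
For $j=1$ this is legitimate for a.a.\ $y$, since $T\K\le\K$. Moving the difference operator onto $(1-\chi)G$ shows
\begin{equation}\label{far}
\Big|\int\Sigma:(1-\chi)G\Big|\le\|z\|_{L^2(B_{\rho'})}^2+C'r^{2j}\int\phi_0\K V .
\end{equation}
The mollification of $z$ on scale $s$ is $O(r^js^{-j})$. Therefore the inequalities of Sobolev and Korn give
\begin{equation}\label{low}
\|z\|_{L^{5/2}(B_{\rho'})}^2+\|\chi G\|_{L^{5/2}}^2\le\eps\|Dz\|_{L^2(B_{\rho'})}^2+C'r^{2j}.
\end{equation}
By \eqref{sh}, the left-hand side controls the squared $L^2$ norms with the weights $\kappa$ and $\kappa^y$.

For $j=1$ we have $\delta\sigma:\delta S=\kappa^y|\delta S|^2+\frac12\delta\kappa\,\delta V$. By \eqref{var}, $\M(|\delta\sigma|^2/\kappa^y)\le Ce_1$ and
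\[
\tfrac12\M\!\int\zeta^2\delta\kappa\,\delta V=\int\zeta^2gV-\tfrac12\int V\,\M(\delta(\zeta^2)\,\delta\kappa)\ge\tfrac12\int\zeta^2gV-C'r^2\int_{B_7}\kappa V .
\]
Let $\mathcal E_1(\rho)$ be the integral of $e_1$ over $B_\rho\times[-\rho,0]$ and over the profiles. It is finite by \eqref{E0}. With a cutoff in time, \eqref{diff}--\eqref{low} give $\mathcal E_1(\rho)\le\frac12\mathcal E_1(\rho')+C'r^2$. The usual iteration lemma \cite[Ch.\,V, Lem.\,3.1]{Gia} yields $\mathcal E_1(5)\le Cr^2$.

\step{Step 4. Second differences:}
Now let $j=2$ and $\rho'\le2$, so that $Dz=d$. Define $\mathcal E_2$ in the same way from $e_2=\kappa|d|^2+|E|^2/\bar\kappa+Q/\lambda$. It is finite by \eqref{E0}, \eqref{DS} and \eqref{g1}. By \eqref{key}--\eqref{coer},
\[
\int\zeta^2(\sigma-T\sigma):d\ge c\int\zeta^2e_2-\frac{C'}\lambda\int_{B_{\rho'}}g^2-C'\int_{B_3}(r^2e_1+r^4\kappa V).
\]
In $\int(2E-\kappa d+gS):\chi G$ the first two terms are treated by \eqref{low}. For the third we use \eqref{hardy} and the weighted Calder\'on--Zygmund and Korn inequalities:
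\[
\int g|S||\chi G|\le\frac{C'}\lambda\int_{B_{\rho'}}g^2+\eps\int_{B_{\rho'}}\kappa(|d|^2+|z|^2).
\]
Together with Steps 2 and 3 this gives
\[
\int_{B_\rho}|z(0)|^2+\mathcal E_2(\rho)\le\tfrac12\mathcal E_2(\rho')+C'r^4 .
\]
Iterating, we find $\|(1-T)v(0)\|_{L^2(B_1)}\le Cr^2$. The limit $r\to0$ gives the required bound for $\Delta v(0)$.
\end{proof}

\section{A global regularity theorem}\label{s4}

\begin{theorem}[Main result]\label{main}
There is an absolute constant $\delta>0$ with the following property. Let $\nu_0,\nu_1,\nu_2,\alpha_1,\alpha_2>0$ satisfy
\[
\max\{\nu_0,\nu_1\}\le\delta\,\nu_2 .
\]
Let $u_0,\omega_0,k_0\in C^\infty(\mathbb T^3)$ with $\diver u_0=0$, $\omega_0>0$ and $k_0>0$, and let $f\in C^\infty(\mathbb T^3\times[0,\infty[)$. Then \eqref{K} has a unique smooth solution $(u,\nabla p,\omega,k)$ on $\mathbb T^3\times[0,\infty[$ with these initial values and with $\omega,k>0$.
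\end{theorem}

In particular, this solution is a weak solution in the sense of \cite{MN} with zero defect measure, and both energy inequalities of \cite{MN} are equalities. The theorem follows at once from three statements about a smooth solution on $[0,T[$, where $T<\infty$ and $\nu_2=1$.

\begin{proposition}[Frequency]\label{pom}
There is an absolute $\delta_1>0$ such that, if $\nu_1\le\delta_1$, then $\omega$ is uniformly H\"older continuous on $\mathbb T^3\times[0,T[$. Here $\nu_0$ is arbitrary.
\end{proposition}

\begin{proposition}[Velocity]\label{pu}
There is an absolute $\delta_0>0$ such that, if $\nu_0\le\delta_0$ and $\omega$ is uniformly continuous on $\mathbb T^3\times[0,T[$, then $\sup_{t<T}\|u(t)\|_{C^{1/60}}<\infty$. Here $\nu_1$ is arbitrary.
\end{proposition}

\begin{proposition}[Continuation]\label{pc}
If $\sup_{t<T}\|u(t)\|_{C^{1/60}}<\infty$, then the solution extends smoothly beyond $T$.
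\end{proposition}

The first two are proved in Section~\ref{s5}, the third in Appendix~\ref{sA}.

\section{Proof of the regularity theorem}\label{s5}

\subsection{Convection and expansion of positivity}\label{s5.1}

We write $q=q_{\eps_0}$, where $\eps_0>0$ is small depending on the data.

\begin{lemma}\label{drift}
There are $R_*,C$, depending on the data, such that for $d\le R\le R_*$ and all intervals $I\subset[0,T[$
\[
\int_I\Big(\fint_{B_d(x)}|u|^6\Big)^{1/3}\le C\Big(|I|R^{-3}+R^2\log\frac2d+R\sum_{\rho=2^jd\le R,\ j\ge0}\frac1\rho\int_Iq(x,\rho,t)\dd t\Big).
\]
\end{lemma}
\begin{proof}
Let $\phi=(d+|\cdot-x|)^{-2}$, and let $\zeta$ be a cutoff between $B_R(x)$ and $B_{2R}(x)$. Test the equation for $\log k$ with $\zeta^2\phi$. By \eqref{basic} and the inequalities of Young and Jensen,
\[
\iint(|Du|^2+|\nabla\sqrt k|^2)\zeta^2\phi\le C\Big(R\log\frac2d+|I|R^{-4}+\iint|\zeta u|^2\phi+\sum_\rho\rho^{-4}\int_I\int_{B_\rho(x)}k\Big).
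\]
Apply \eqref{SP} to $(\sqrt k-\sqrt q)_+$. Up to a term that is absorbed on the left, the sum is at most $C\sum\rho^{-1}\int_Iq$. Put $\mathcal D=\int|\nabla(\zeta u)|^2\phi$. Since $\phi\in A_2$, Korn's inequality gives $\mathcal D\le C\int|Du|^2\zeta^2\phi+CR^{-4}$. The term $\int|\zeta u|^2\phi\le CR^2\mathcal D$ is absorbed if $R_*$ is small. Finally, $|\fint_{B_d}u|\le C\int|\nabla(\zeta u)|\phi$, so Sobolev's inequality gives $(\fint_{B_d}|u|^6)^{1/3}\le CR\mathcal D$.
\end{proof}

Suppose that a rescaled solution satisfies $q(0,\rho,t)\le A\rho^4$ for all $\rho\ge1$ on an interval $I$ of length at most $A$. Use the lemma with $R=r^{4/7}$, and use \eqref{basic} for larger balls. For small $r$ we get
\begin{equation}\label{bsmall}
\int_I\fint_{B_\rho}|b|^2\le C_A\,r^{1/4}\qquad\text{for all }\rho\ge1 .
\end{equation}

\begin{lemma}\label{local}
For $\Lambda\ge1$ and $\eps>0$ there are $A,c>0$ with the following property. Let $k\ge0$ satisfy $D_tk\ge\diver(ak\nabla k)$ in $B_2\times[0,A]$, where $\Lambda^{-1}\le a\le\Lambda$, $\diver b=0$ and $\|b\|_{L^2_tL^6_x}\le c$. If $|\{k(0)\ge1\}\cap B_1|\ge\eps|B_1|$, then $k\ge c$ in $B_1\times[A/2,A]$.
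\end{lemma}
\begin{proof}
In the time $\sigma=\log(1+t)$, the function $K=(1+t)k$ satisfies $\partial_\sigma K+\tilde b\cdot\nabla K\ge K+\diver(aK\nabla K)$, where $\tilde b=(1+t)b$. For small $\beta>0$ put $g=\beta/(K+\beta)$ and $Y=\int g\zeta^2$. Here $\zeta$ is a cutoff with $\{\zeta>0\}=B_{7/4}$ and $\int\zeta^2=1$. Then
\[
Y'\le-\int\Big(g(1-g)+\frac\beta\Lambda(1-g)|\nabla g|^2\Big)\zeta^2+C\beta+C\|\tilde b\|_{L^1}.
\]
The integrand dominates $c\sqrt\beta\,(g(1-g)+|\nabla F(g)|)\zeta^2$, where $F'=g^{1/2}(1-g)$. Fix a small $\eps'>0$. By compactness in $BV$, the integral is at least $c(\eps')\sqrt\beta$ whenever $\eps'\le Y\le1-\eps'$. Initially $Y\le1-c\eps$. If first $\beta$ and then $b$ are small enough, it follows that $Y\le2\eps'$ for $\sigma\ge C\beta^{-1/2}$. Choose $A$ so that this holds on a final $\sigma$-interval of length $1/\beta$.

On that interval replace $K$ by $K/\beta$ and $\sigma$ by $\beta\sigma$. The set $\{K<1\}$ has measure at most $C\eps'$ over $B_{3/2}$, and we may assume that the new drift $\hat b$ has norm at most $1$ in $L^2L^6$. Let $\lambda_j=\frac12+2^{-j-1}$, let $\zeta_j$ be the usual shrinking cutoffs, and put $w_j=\zeta_j\min\{(\lambda_j-K)_+,\frac14\}$. Testing with $(\lambda_j-K)_+\zeta_j^2$ gives
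\[
U_j:=\sup_\sigma\int w_j^2+\iint|\nabla w_j|^2\le C^{j+1}\iint(1+|\hat b|)1_{\{K<\lambda_j,\ \zeta_j>0\}} .
\]
Hence $U_0$ is small, and $U_j\le C^j\|w_{j-1}^{7/3}\|_{L^2L^{6/5}}\le C^jU_{j-1}^{7/6}$. If $\eps'$ is small in terms of $\Lambda$, then $U_j\to0$. Thus $K\ge\frac12$ in $B_1$ during the second half of the interval.
\end{proof}

For $b=0$ the lemma also holds for bounded weak supersolutions with $\nabla k\in L^2$ and a.a.\ initial times. The proof is the same; see also \cite[Ch.\,4, Prop.\,7.1]{DGV}.

\begin{proposition}\label{exp}
For $\Lambda\ge1$ and $\eps>0$ there are $A,c>0$ depending only on $\Lambda,\eps$, and $s_0>0$ depending also on the data, with the following property. Let $s\le\min\{s_0,t\}$ and $\bar\omega\in[\omega_-,\omega_+]$, and assume $\Lambda^{-1}\le\bar\omega/\omega\le\Lambda$ in $B_{2d}(x)\times[t-s,t]$. Then
\[
\inf_{B_d(x)}k(t)<c\,\bar\omega d^2/s\quad\Longrightarrow\quad q_\eps(x,d,t-s)\le A\,\bar\omega d^2/s .
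\]
\end{proposition}
\begin{proof}
By \eqref{basic}, the hypothesis forces $d\ge c'\sqrt s$, and the conclusion is trivial for $d\ge Cs^{1/5}$. For the other $d$, suppose we know, for some $d'\in[2d,Cd]$, that
\begin{equation}\label{ind}
q(x,\rho,t')\le C\rho^2/(t-t')\qquad\text{for }\rho\ge d',\ t-s\le t'<t .
\end{equation}
Since also $q\le C\rho^{-3}$, we have $\int q\dd t'\le C\rho^2\log(1/s)$. Lemma~\ref{drift} with $R=Cs^{1/5}$ bounds the squared norm of the rescaled drift by $Cs^{2/5}\log(1/s)$. For small $s_0$ the conclusion then follows from Lemma~\ref{local}, after the damping has been removed by an exponential factor.

For $\bar\omega=1$, $\Lambda=\omega_+/\omega_-$ and $\eps=\eps_0$, this proves the assertion by downward dyadic induction on $d$, because \eqref{ind} with $d'=2d$ follows from the assertion for larger radii. In the general case, this special case supplies \eqref{ind} with $d'=Cd$.
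\end{proof}

\subsection{Continuity of the frequency}\label{s5.2}

We prove Proposition~\ref{pom}. In this subsection constants may depend on the data unless they are called absolute. Let $A$ be given by Proposition~\ref{exp} for $\eps_0$, $\bar\omega=1$ and $\Lambda=\omega_+/\omega_-$. For $n\ge2$ and $\xi\in[\omega_-,\omega_+]$ define
\begin{align*}
m(x,d,t)&=\sup_{R\ge1,\ 0\le t'\le t}R^{-3}\min\Big\{q(x,Rd,t'),\frac{AR^2d^2}{t-t'}\Big\}\in[k_-,C(1+d^{-3})],\\
O^\pm(x,d,t,\xi)&=d^{-3}\int\Big(1+\frac km\Big)^{-\nu_1}(\omega-\xi)_\pm^n\,\Big\langle\frac{y-x}d\Big\rangle^{-8}\dd y ,
\end{align*}
where $z_\pm=\max\{\pm z,0\}$. We claim that, for some $n$,
\begin{equation}\label{claim}
\sup\frac{O^+O^-}{d^{1/10}m^{1/40}}<\infty .
\end{equation}
Given this, choose $\xi$ with $O^+=O^-$. The Cauchy--Schwarz inequality yields $(\fint_{B_d}|\omega-\xi|^{n/2})^2\le Cd^{1/80-3\nu_1}$ for $d\le1$. If $\nu_1<1/240$, Campanato's criterion gives H\"older continuity in $x$. H\"older continuity in $t$ follows by interpolation, since $\partial_t\omega\in L^2(0,T;W^{-1,1})$ by \eqref{basic}.

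\step{Step 1. Rescaling and a weighted inequality:}
Suppose that \eqref{claim} fails for all $n$. The quotient is bounded if $t$ stays away from $T$ or $d$ stays away from $0$. For each $n$ we can therefore choose $(x_n,d_n,t_n,\xi_n)$, with $t_n\ge T/2$ and $d_n\le e^{-n^2}$, at which the quotient is at least $1$ and at least half its supremum over $t\le t_n$. Rescale with $r=d_n$, $\ell_0=m(x_n,d_n,t_n)$ and $\bar\omega=1$. Put
\[
\theta^\pm=\frac{(\omega-\xi_n)_\pm}{(O^\pm)^{1/n}},\qquad\varrho_1=(1+k)^{-\nu_1},\qquad X^\pm_R(t)=R^{-3}\int\varrho_1(\theta^\pm)^n\langle x/R\rangle^{-8},
\]
where $O^\pm$ is evaluated at the chosen point. Write $X^\pm=X_1^\pm$. Then $X^\pm(0)=1$, $(\theta^\pm)^n\le C^nd_n^{-1/10}$, and
\begin{equation}\label{ext}
X_R^+X_R^-\le2R^{1/10}\max\{m^{1/40},m^{1/40-2\nu_1}\},\qquad m=m(0,R,t).
\end{equation}
Fix $s\ge2$, and let $n$ be large. Since $\inf_{B_1}k(0)\le1$, Proposition~\ref{exp} gives $q(0,R,t)\le AR^2/|t|$ for $R\ge1$ with $R^2>|t|/c$. Then $m(0,1,0)=1$ gives $q\le R^3$ as well. For the remaining $R\ge1$, use the proposition on a larger ball with a smaller $\eps$. Thus
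\begin{equation}\label{qb}
q(0,R,t)\le C_s\min\{R^3,R^2/|t|\},\quad m(0,R,t)\le C_sR^3\qquad(R\ge1,\ -s\le t\le0).
\end{equation}
In the same way every $q_\eps(0,R,\cdot)$ is bounded on $[-s,-\frac12]$.

Let $\theta$ be $\theta^+$ or $\theta^-$. Let $y=1$, or $y=(\theta^j-N)_+$ with $1\le j\le n/2$ and $N\ge0$. Then $y$ is a convex function of $\omega$. Let $\varrho(k)=\prod_i(k+m_i)^{-\epsilon_i}$ with fixed $m_i,\epsilon_i>0$ and $\sum\epsilon_i=\nu_1$, so that $\varrho'^2\le\nu_1\varrho\varrho''$. For a fixed Lipschitz weight $\chi$ with $\chi^2+|\nabla\chi|^2\le C\jx^{-7}$ we have
\begin{equation}\label{F}
\frac{\mathrm d}{\mathrm dt}\int\varrho y^2\chi^2+c\int\mu\chi^2\big(\nu_1\varrho|\nabla y|^2+\varrho''y^2|\nabla k|^2\big)\le C\nu_1\int\varrho\mu y^2|\nabla\chi|^2+o(1),
\end{equation}
with absolute $c,C$. To see this, put $Y_1=\sqrt{\nu_1\varrho}\,\chi|\nabla y|$, $Y_2=\sqrt{\varrho''}\chi y|\nabla k|$ and $Y_3=\sqrt{\nu_1\varrho}\,y|\nabla\chi|$. Diffusion contributes at most
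\[
\int\mu\big(-2Y_1^2-Y_2^2+2(1+\nu_1)Y_1Y_2+4Y_1Y_3+2Y_2Y_3\big),
\]
and production has a good sign. By \eqref{bsmall}, convection and damping contribute $O(C^nd_n^{1/8-1/10})=o(1)$ in $L^1(-s,0)$.

Let $B$ be a ball of radius $R$ in which $\{\mu>M,\ \chi y\ne0\}$ has relative measure at most $\eps\le\frac12$. Applying \eqref{SP} to $\sqrt\varrho\,y\chi(\sqrt\mu-\sqrt M)_+$ gives
\begin{equation}\label{S}
\int_B\varrho\mu y^2\chi^2\le2M\int_B\varrho y^2\chi^2+C\eps^{2/3}R^2\!\!\int_{B\cap\{\mu>M\}}\!\!\varrho\mu\big(\chi^2|\nabla y|^2+\chi^2y^2|\nabla\log k|^2+y^2|\nabla\chi|^2\big).
\end{equation}
This holds with an absolute $C$ when $j\ge\omega_+/\omega_-$, because then $y|\nabla\log\omega|\le|\nabla y|$. With $k$ in place of $\mu$ it holds for all our $y$.

\step{Step 2. A priori bounds:}
Since $X_R^\pm\ge R^{-3}X^\pm$, \eqref{ext} and \eqref{qb} give
\[
\tilde X^\pm:=\int\varrho_1(\theta^\pm)^n\jx^{-7}\le C_s/X^\mp .
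\]
Use \eqref{F} with $\varrho_1$ and $\chi^2=\jx^{-8}$. Estimate its right-hand side on dyadic balls by the $k$-version of \eqref{S} with $M=1+q$. As $\eps_0$ is small, this yields $\dot X^\pm\le C_s\min\{\tilde X^\pm,X^\pm/|t|\}+o(1)$. The first bound gives $(X^+X^-)'\le C_s+o(1)$, so $X^+X^-\ge\frac12$ near $t=0$. Therefore $\dot X^\pm\le C_sX^\pm+o(1)$ throughout, and
\begin{equation}\label{Xb}
X^\pm\ge c_s,\qquad\tilde X^\pm\le C_s\qquad\text{on }[-s,0].
\end{equation}
The same computation with $\chi^2=\jx^{-7}$ gives, uniformly for all our $y$,
\begin{equation}\label{ap}
\int_{-s}^{-1/2}\!\!\int\varrho_1\mu\Big(|\nabla y|^2+y^2\frac{|\nabla k|^2}{(1+k)^2}+\frac{y^2}{\jx^2}\Big)\jx^{-7}\le C_s .
\end{equation}
Also, \eqref{ren} with $\Phi'=\log^+(N/k)$ bounds $\nabla\min\{k,N\}$ in $L^2_{\rm loc}$.

\step{Step 3. The limit:}
Pass to a subsequence along which $k_n$ $\Gamma$-converges on $\R^3\times{]{-}\infty,-\frac12[}$, and let $\mathcal P$ be the open set where the $\Gamma$-limit is positive. On compact subsets of $\mathcal P$ we have $k_n\ge c$. Every other point is a limit of points at which $k_n\to0$. Proposition~\ref{exp} on small balls shows that the time sections of $\mathcal P$ increase. Let $U$ be the section at $t=-1$ and $Z=\R^3\setminus U$. If $B_R(x)$ meets $Z$, the proposition gives, for large $n$,
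\begin{equation}\label{Zq}
q_\eps(x,R,t)\le C_\eps R^2/(-1-t),
\end{equation}
locally uniformly in $t<-1$ and uniformly for larger radii. In particular, $k_n\to0$ locally in measure on $Z\times\{t<-1\}$.

By \eqref{F} and \eqref{ap}, spatial mollifications of $\varrho_1$ and $\varrho_1\theta^2$ are bounded in $BV$ in time. Together with the gradient bounds this gives $k_n\to k<\infty$ a.e., and $\theta_n^\pm\to\theta^\pm$ a.e.\ in $\mathcal P$, along a subsequence. By \eqref{Xb}, $\theta^\pm\le1$. If $k>0$ at a Lebesgue point $(x,t)$, then $(x,t')\in\mathcal P$ for all $t'>t$. Hence $\{k>0\}=\mathcal P$ up to a null set.

Let $\varphi=1_{\{\theta=1\}}=\lim_j\theta^j$. By \eqref{ap}, $\nabla\varphi\in L^2_{\rm loc}(\mathcal P)$, so $\varphi$ is locally constant in $x$. Let $\chi$ be supported in a cylinder compactly contained in $\mathcal P$. By \eqref{S}, the integral of the right-hand side of \eqref{F} over $[t',t'']$ is at most $C_\eps(t''-t')+C\eps^{2/3}+o(1)$, uniformly in $j$. Thus $\varphi(t)\int\varrho_1\chi^2$ has no upward jumps, and $\varphi$ is nonincreasing in $t$.

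Let $U^\pm$ be the union of the components of $U$ on which $1_{\{\theta^\pm=1\}}\to1$ as $t\uparrow-1$. These two sets are disjoint, and we have shown:
\begin{itemize}
\item[(a)] On $\{k>0\}\cap(U^\pm\times\{t<-1\})$ we have $\theta^\pm=1$. Hence $a_n=1/\omega_n$ converges there to a constant $a^\pm$, along a subsequence.
\item[(b)] On each compact subset of $U\setminus U^\pm$, $(\theta_n^\pm)^n\to0$ a.e.\ during a time interval ending at $-1$.
\end{itemize}
In (b) the convergence also holds in $L^1$ with the weight $\varrho_1$, because $\sqrt{\varrho_1}\,\theta_n^{n/2}$ is locally bounded in $L^\infty L^2\cap L^2H^1$ in $\mathcal P$. If $Z$ were empty, one of $U^\pm$ would be empty, and (b) would contradict \eqref{Xb}. So $Z$ meets some ball $B_{R_0}$ with $R_0\ge1$. By \eqref{Zq} and the definition of $m$ we get $m(0,1,-s)\le C/s$. Therefore
\begin{equation}\label{up}
\limsup_nX^+(-s)X^-(-s)\le Cs^{-1/40+2\nu_1},\qquad C\text{ independent of }s .
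\end{equation}

\step{Step 4. An absolute bound in $U^\pm$:}
Let $D(x)=\dist(x,Z)$. For small $\sigma$ let $\chi_\sigma$ equal $1$ for $D\le\sigma^2$, equal $0$ for $D\ge\sigma$, and be affine in $\log D$ in between. Then $|\nabla\chi_\sigma|\le(D|\log\sigma|)^{-1}$.

By (a), $w=a^\pm\min\{k,N\}$ satisfies $\partial_tw\ge\diver(w\nabla w)$ in $U^\pm\times\{t<-1\}$. Using \eqref{Zq} and \eqref{SP} on Whitney balls of $U$, we see that $1_Uw/D$ is locally square integrable for $t<-1$. Multiply the test functions by $(1-\chi_\sigma)1_{U^\pm}$ and let $\sigma\to0$. This shows that $w1_{U^\pm}$ is a weak supersolution in all of $\R^3$. For $R\ge R_0$ it cannot have a positive lower bound on $B_R$ during a time interval before $-1$, since that would imply $B_R\subset U$. Now apply Lemma~\ref{local} \emph{with $\Lambda=1$} and let $N\to\infty$. For each absolute $\eps_1>0$ we obtain an absolute $A_1\ge1$ such that
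\begin{equation}\label{pure}
\big|\{a^\pm k(t)>A_1R^2/|t|\}\cap U^\pm\cap B_R\big|\le\eps_1|B_R|\qquad\text{for }R\ge R_0\text{ and a.a.\ }t\le-2 .
\end{equation}

\step{Step 5. The contradiction:}
Fix $s$ and a sign, and let $y=\theta^{n/2}$. Take $\varrho=(k+\omega_-/s)^{-\nu_1}$, so that $\varrho_1\le\varrho\le Cs^{\nu_1}\varrho_1$. Where $\mu>1/s$ we have $\nu_1\varrho|\nabla\log k|^2\le4\varrho''|\nabla k|^2$. Let $\zeta$ be a cutoff between $B_{R_1}$ and $B_{2R_1}$, and let $\psi_0=\langle x/R_0\rangle^{-8}$. By \eqref{Xb} and \eqref{ap}, the errors caused by $\zeta$ are $O(C_s/R_1)$. In \eqref{F} we estimate the terms containing $\nabla\psi_0$ by \eqref{S} on the balls $B_R$, $R=2^iR_0$. The gradient terms are absorbed if the relative measures are at most $2\eps_1$ for a small absolute $\eps_1$. For $R\gg R_1$ this is automatic.

First choose $N$ so large that $\{y>N\}\cap B_{2R_1}$ has measure at most $\eps_1|B_{R_0}|$ for all $t\in[-s,-1]$. This is possible by \eqref{Xb} and the bounds for $q_\eps$. Taking $M=1/s$ in \eqref{S}, we find
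\begin{equation}\label{p1}
\int\varrho(y-N)_+^2\zeta^2\psi_0\le Cs^{\nu_1}X^\pm(-s)+C_s/R_1+o(1)\qquad\text{on }[-s,-1].
\end{equation}

Next, by (b), choose $-2<t_2<t_3<-1$ such that the time average over $[t_2,t_3]$ of $\int_{U\setminus U^\pm}\min\{y,N\}^2\zeta^2$ is at most $1/R_1+o(1)$.

Finally, let $\tilde\chi=\chi_\sigma$ in $U\setminus U^\pm$ and $\tilde\chi=1$ elsewhere. We claim that
\begin{equation}\label{layer}
\limsup_n\int_{-s}^{t_3}\!\int\varrho\mu y^2\zeta^2|\nabla\tilde\chi|^2\le C(s,R_1,t_3)/|\log\sigma| .
\end{equation}
Indeed, let $\epsilon=1/|\log\sigma|<\nu_1$. The weight $(k+1)^{\epsilon-\nu_1}(k+\sigma^4)^{-\epsilon}$ lies between $\varrho_1$ and $e^4\varrho_1$. With this weight, \eqref{F} and \eqref{ap} bound the local integral of $\varrho_1\mu y^2|\nabla\log k|^21_{\{k>\sigma^4\}}$ by $C|\log\sigma|$. Apply the $k$-version of \eqref{S} on the finitely many Whitney balls that meet $\{\sigma^2\le D\le\sigma\}\cap B_{2R_1}$. By \eqref{Zq} we may take $M=CD^2$. Hence the integral of $\varrho_1\mu y^2D^{-2}$ over this set is at most $C|\log\sigma|$, which proves \eqref{layer}.

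Use \eqref{F} with $\chi^2=\tilde\chi^2\zeta^2\psi_0$. We have $k_n\to0$ on $Z$, and $\{0<D<\sigma\}\cap B_{2R_1}$ has small measure. By \eqref{pure}, we can therefore take $M=2A_1R^2/|t|$ in \eqref{S} for $t\le-2$, except on a set of times whose measure tends to $0$. On that set, and for $t\ge-2$, we use \eqref{qb}; we may assume $\eps_0\le\eps_1$. Gronwall's lemma gives, for small $\sigma$,
\begin{equation}\label{p2}
\int\varrho y^2\tilde\chi^2\zeta^2\psi_0\le Cs^{C_0\nu_1}X^\pm(-s)+C_s/R_1+o(1)\qquad\text{on }[-s,t_3].
\end{equation}
Here $C_0\ge1$ is absolute and $C$ does not depend on $s$. Now
\[
y^2\le2(y-N)_+^2+2y^2\tilde\chi^2+2\min\{y,N\}^21_{U\setminus U^\pm}.
\]
Average over $[t_2,t_3]$, use \eqref{p1}, \eqref{p2} and \eqref{Xb} on $[-2,0]$, and let $R_1\to\infty$. We obtain $\liminf_nX^\pm(-s)\ge cs^{-C_0\nu_1}$ for both signs. If $(2C_0+2)\nu_1<1/40$, this contradicts \eqref{up} as $s\to\infty$. Proposition~\ref{pom} is proved.

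\subsection{Blow-up of the velocity}\label{s5.3}

We turn to Proposition~\ref{pu}. Let $\psi=c\jx^{-6}$ with $\int\psi=1$, and $\psi_r=r^{-3}\psi(\cdot/r)$. Define
\[
\ell(x,r,t)=\Big(\int k^{3/4}(y,t)\,\psi_r(y-x)\dd y\Big)^{4/3},\qquad
\mathcal H(t_0)=\sup_{t\le t_0,\ x\ne y}\frac{|u(x,t)-u(y,t)|}{|x-y|^\alpha\,\ell(x,|x-y|,t)^{\sqrt P}} .
\]
We have $k_-\le\ell\le C(1+r^{-3})$ and
\begin{equation}\label{comp}
\ell(y,\rho,t)\le C\big(\rho/r+r/\rho+|x-y|/r\big)^{12}\ell(x,r,t).
\end{equation}
If $3\sqrt P\le1/60$, then $\|u(t)\|_{C^{1/60}}\le C(1+\mathcal H(t))$. Suppose that the proposition is false. Then there are solutions with $P=P_n\to0$, each with uniformly continuous $\omega$ and unbounded $\mathcal H$.

For each of them choose $(x_0,y_0,t_0)$ at which the quotient is at least $\frac12\mathcal H(t_0)$, with $\mathcal H(t_0)$ very large. As $\mathcal H(t_0)\to\infty$, we have $t_0\to T$. Also $r=|x_0-y_0|\to0$, since interpolation with the $L^2$ bound gives $\|u\|_\infty=o(\mathcal H)$. Rescale with $\ell_0=\ell(x_0,r,t_0)$, $\bar\omega=\omega(x_0,t_0)$ and $\gamma=\mathcal H(t_0)r^\alpha\ell_0^{\sqrt P}$. In the new variables put
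\[
\ell_R(t)=\ell(0,R,t),\quad\ell=\ell_1,\quad\bar k_R=\fint_{B_R}k,\quad\tau(t)=-P\int_t^0\ell .
\]
Then $\ell(0)=1$ and $R^{-4}\ell\le\ell_R\le R^4\ell$ for $R\ge1$. Let $I=[t_*,0]$ be the maximal interval on which
\begin{equation}\label{win}
|\log\ell|\le P^{-3/4},\qquad\tau\ge-1/P .
\end{equation}
Its length is at most $P^{-2}\exp(P^{-3/4})$.

Call a quantity \emph{negligible} if, for fixed $n$, it tends to $0$ as $\mathcal H(t_0)\to\infty$. On $I$ the force and the damping are negligible. So is $a-1$ on bounded sets, and so is $b$ in the sense of \eqref{bsmall}. We choose $\mathcal H(t_0)$ so large that negligible quantities, for all radii up to $1/P$, still tend to $0$ as $n\to\infty$ after multiplication by the $P$-dependent bounds below. We write $e(t)$ for terms negligible in $L^1(I)$. \emph{From now on constants do not depend on $n$.}

\step{Step 1. Evolution of the level:}
Put $h=k/\ell$. Test \eqref{ren}, for $\Phi=k^{3/4}$, with $\psi$. We claim that
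\begin{align}
\dot\ell/\ell&\ge c\,\ell\int\big(|\nabla h^{7/8}|^2+h^{7/4}\jx^{-2}\big)\psi-C\min\{\ell,\bar k_1\}-e,\label{L1}\\
\dot\ell/\ell&\ge\tfrac47\,\ell\int h^{7/4}\Delta\psi-e .\label{L2}
\end{align}
For $a=1$ and $b=0$, both follow from $\Delta\psi\ge c\jx^{-8}-C1_{B_1}$ and
\[
\int_{B_1}h^{7/4}\le\eps\int_{B_1}|\nabla h^{7/8}|^2+C_\eps\Big(\int_{B_1}h^{3/4}\Big)^{7/3},\qquad\int h^{3/4}\psi=1 .
\]
Convection is absorbed by Young's inequality, up to a negligible term. The coefficient $a$ causes an error bounded by a data-dependent multiple of $\ell\int|a-1|^2h^{7/4}\jx^{-8}$. For $|x|\le d_0/r$, with $d_0$ small, it is absorbed. On the remaining dyadic shells, the averages of $k$ are bounded independently of $r$ by \eqref{basic}. There the Gagliardo--Nirenberg inequality bounds the error by a small part of the gradient term plus a negligible term. This gives \eqref{L1}. Integrating \eqref{L1} shows that the absorbed errors are themselves negligible, which gives \eqref{L2}. The scaled versions hold for $\ell_R$, with a factor $R^{-2}$ on the right.

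For a bounded $\tau$-interval $J$ write $\E F=P\int_{\{\tau(t)\in J\}}F\dd t$, so that $\E\ell=|J|$. By \eqref{L1}, \eqref{win} and the inequalities of Sobolev and H\"older,
\begin{equation}\label{hb}
\E\Big[\ell\Big(\int|\nabla h^{7/8}|^2\psi+\int_{B_2}h^{9/4}+\int h\jx^{-5.9}\Big)\Big]\le C|J|+o(1).
\end{equation}
The $L^{9/4}$ bound holds on every fixed ball. The scaled version of \eqref{hb} has $C\,\E\ell_R+o(1)$ on the right. In particular, $k\nabla k$ and $k^2$ are locally integrable over $I$ with bounds depending only on $P$. So in the local identities below we may put $a=1$ and $b=0$, up to negligible errors.

\step{Step 2. The level cannot drop quickly:}
We show that $\ell\le P^{-C}$ on $I$. Fix $t'\in I$ and let $t$ minimize $\ell$ on $[t',0]$. Put $\beta(s)=\min_{[t',s]}\ell$ and $R=1/P$. Let $\phi\ge0$ be the compactly supported solution of $-\Delta\phi=1_{B_1}/|B_1|-1_{B_R}/|B_R|$. Use \eqref{ren} with $\Phi=\log(1+k/\beta)$, for which $k/2-\beta\le\Psi\le k$. The time dependence of $\beta$ has a good sign. Hence
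\[
\int_{t'}^t\bar k_R\le C\int_{t'}^t(\bar k_1+\ell)+2\int\phi\log\Big(1+\frac{k(t)}{\ell(t)}\Big)+1\le CR^2\log R .
\]
The scaled form of \eqref{L1} gives $\log\ell_R(t')-\log\ell_R(t)\le C\log R$. The assertion follows.

Thus $\ell^{\sqrt P}\le1+o(1)$ on $I$. By \eqref{comp},
\begin{equation}\label{vb}
|v(x,t)-v(y,t)|\le|x-y|^\alpha\big(C\ell(t)\big)^{\sqrt P}\big(|x|+|x-y|+|x-y|^{-1}\big)^{12\sqrt P}.
\end{equation}
At $t_*$, either $\tau=-1/P$ or $\ell^{\sqrt P}=\exp(-P^{-1/4})\to0$.

\step{Step 3. Convergence to a Stokes flow:}
Use $\tau$ as time, and let $\tau_*=\lim\tau(t_*)\in[-\infty,0]$. Along a subsequence, $k/\ell\rightharpoonup\K$ in $L^{9/4}_{\rm loc}$. By \eqref{hb} and Jensen's inequality, $1\le\int\K\psi\le C$. Use \eqref{ren} with $\Phi=\log(1+k/\beta_n)$, where $\beta_n=\exp(-2P^{-3/4})$. The time derivative contributes $O(P^{1/4})$ to $\E$, and $\E\int_B|\Psi-k|\to0$ for every ball $B$. Hence, for $0\le\zeta\in C_c^\infty$,
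\begin{equation}\label{sup}
\limsup_n\E\int\zeta\frac{|\nabla\Psi|^2}k\le-\int\K_J\Delta\zeta,\qquad\K_J=\int_J\K\dd\tau .
\end{equation}
By convexity, $\Delta\K+|\nabla\K|^2/\K\le0$ for a.a.\ $\tau$. Mollification preserves this inequality, so $\K^2$ is superharmonic.

By \eqref{vb}, the bound \eqref{R} holds uniformly for $v_n$. Testing \eqref{scaled} with $\mathbb P(\phi_0w_n)$ gives \eqref{EI} with viscosity $ak/\ell$, up to negligible terms. With \eqref{hb} it follows that $\E\int\phi_0akV\le C(1+|J|)$. Consequently, integrals of $v_n$ against compactly supported solenoidal fields are asymptotically equicontinuous in $\tau$. These integrals determine a solenoidal field of sublinear growth up to a constant. Therefore $v_n-v_n(0,\tau)\to v$ locally uniformly, along a subsequence. The limit satisfies the H\"older bound of Definition~\ref{def}, and
\begin{equation}\label{non}
v(\cdot,0)\text{ is not constant},\qquad v(\cdot,\tau_*)=0\ \text{ if }\tau_*>-\infty .
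\end{equation}
In particular, $\tau_*<0$.

By \eqref{hb}, $\nabla(k/\ell)$ is bounded in some $L^s_{\rm loc}$ with $s>1$. So the weak limit $\Sigma$ of $(k/\ell)Dv_n$ satisfies $\int\Sigma:\Xi=-\int v\cdot\diver(\K\Xi)$ for symmetric test tensors $\Xi$. Replace $\Xi$ by $\Xi/\K_\eps$, where $\K_\eps$ is a mollification. Since $\K(\tau)\in L^5_{\rm loc}\cap W^{1,5/4}_{\rm loc}$ is locally bounded below, we get $\Sigma=\K Dv$. By lower semicontinuity, $(v,\K)$ is a Stokes flow.

All terms of the energy identity other than the dissipation converge, the tails being controlled by \eqref{hb}. By Lemma~\ref{energy}, the dissipation converges too. Expanding the square, we obtain, for every test tensor $\Xi(x,\tau)$,
\begin{equation}\label{strong}
\E\int\phi_0\,ak|Dv_n-\Xi|^2\longrightarrow\int_J\int\phi_0\K|Dv-\Xi|^2 .
\end{equation}

\subsection{Identification of the limit}\label{s5.4}

Let ${]\tau_0,0]}$ be the maximal interval on which $v(\tau)$ is not constant. We show that the flow is quasi-static on each compact interval $J\subset{]\tau_0,0[}$. This finishes the proof. Indeed, if $\tau_0>-\infty$, then $v(\tau_0)=0$ by \eqref{non} and continuity, and we continue the flow to the past by $v=0$, $\K=1$. In either case Theorem~\ref{liou} contradicts \eqref{non}.

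\step{Step 1. A pointwise lower bound:}
We claim that for every $\rho$ and all large $n$
\begin{equation}\label{klam}
k\ge c_\rho\lambda\qquad\text{in }B_\rho\text{ while }\tau\in J .
\end{equation}
Enlarging $\rho$, we have $\int_{B_\rho}|Dv_n|^2\ge c$ for all $\tau$ within some distance $3\tau_1$ of $J$. Otherwise some $v(\tau)$ would be a rigid motion, and thus constant.

Consider a time interval $[s,t]$ in this range whose $\tau$-length is at least $\tau_1$. Then
\begin{equation}\label{fill}
P\int_s^t\bar k_1\ge c,\qquad k(t)\ge\frac c{t-s}\quad\text{in }B_{2\rho}.
\end{equation}
The first inequality holds because $\fint_{B_1}\K\ge c$. Together with \eqref{hb}, it shows that $|\{k\ge c\ell\}\cap B_1|\ge c$ on a set of times $t'$ of $\tau$-measure at least $c$. For fixed $A$, the times with $\ell(t')(t-t')\le A$ have $\tau$-measure $O(P^{1/4})$ by \eqref{win}. So Proposition~\ref{exp} with $\Lambda=2$ applies from a suitable $t'$ and gives the second inequality.

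Let $G$ be the multiple of $(4\rho^2-|x|^2)_+^4$ with integral $1$, and put $H=\int G\log k$. Then $\Delta G\ge cG-C1_{B_{\rho'}}$ for some $\rho'<2\rho$. Fix a small $\eps$. At times when $k\ge c/|I|$ in $B_{2\rho}$ and $q_\eps(0,2\rho,t)\le\eps\lambda$, \eqref{ren} and \eqref{SP} give
\begin{equation}\label{H}
\dot H\ge c\lambda+c\int Gk-e\ge c\lambda+c\exp H-e .
\end{equation}
If instead $q_\eps(0,2\rho,t')>\eps\lambda$, then Proposition~\ref{exp} gives $k(t'+s)\ge c/s$ in $B_{2\rho}$ for all $s\ge A'/\lambda$, with a constant $A'$.

Now let $\tau(t)\in J$ and $t_1=t-A'/\lambda$. Define $s_i$ by $\tau(s_i)=\tau(t)-i\tau_1$. If $t_1\le s_1$, then \eqref{klam} follows from \eqref{fill}. Let $t_1>s_1$. On $[s_2,t_1]$ we have $k\ge c/|I|$ in $B_{2\rho}$ and $|H|\le CP^{-3/4}$. By \eqref{fill} and \eqref{H}, the inequality $q_\eps\le\eps\lambda$ cannot hold on all of $[s_2,t_1]$, since $H$ would then increase by $c/P$. Let $t'$ be the supremum of the times in this interval at which it fails. If $t'+A'/\lambda<t_1$, then \eqref{H} holds on $[t'+A'/\lambda,t_1]$ and starts from $\exp H\ge c\lambda$. Solutions of this differential inequality blow up within time $C/\lambda$. In either case $t-t'\le C/\lambda$, and $k(t)\ge c/(t-t')\ge c\lambda$. This proves \eqref{klam}.

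\step{Step 2. A slowly varying background:}
Write $o_R(1)$ for terms that vanish when first $n\to\infty$ and then $R\to\infty$. The averages of the superharmonic function $\K_J$ over $B_R$ decrease to a limit $\K_\infty$. Hence $(-\Delta\K_J)(B_R)=o(R)$. By \eqref{sup} and Poincar\'e's inequality, $\E\fint_{B_R}|k-\bar k_R|=o_R(1)$. Using this on the balls $B_{2^iR}$, and \eqref{hb} for the tails, we get $\E\int|k-\bar k_R|\psi_R=o_R(1)$. Since $|\ell_R-\bar k_R|\le\frac43\int|k-\bar k_R|\psi_R$, this proves the first of the relations
\begin{equation}\label{flat}
\E\int|k-\ell_R|\psi_R=o_R(1),\qquad R^2\,\E|\dot\ell_R/\ell_R|=o_R(1).
\end{equation}
For the second, put $h=k/\ell_R$. As $\Delta\psi_R\ge0$ outside $B_R$, \eqref{L2} gives
\[
R^2\dot\ell_R/\ell_R\ge-C\ell_R\Big(\fint_{B_R}|h^{7/4}-1|+\int(1-h)_+\psi_R\Big)-e .
\]
The mean of the right-hand side is $o_R(1)$, by the first relation and the scaled $L^{9/4}$ bound. Moreover, $\E(\dot\ell_R/\ell_R)\to0$ by \eqref{win}.

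Let $R_n\to\infty$ so slowly that the left-hand sides of \eqref{flat} tend to $0$ for $R=R_n$, that $PR_n^2\to0$, and that $\hat\ell:=\ell_{R_n}$ satisfies $\E\hat\ell\to\K_\infty$. For $h=k/\hat\ell$ we have, up to negligible terms,
\[
\partial_t\tfrac12(1-h)_+^2\le\hat\ell\,\Delta\Theta(h)+|\dot{\hat\ell}/\hat\ell|,\qquad\Theta(h)=\int_h^\infty s(1-s)_+\dd s\asymp(1-h)_+^2 .
\]
Test with the Newton potential of $1_{B_\rho}/|B_\rho|-1_{B_{R_n}}/|B_{R_n}|$, which has mass $O(R_n^2)$. This yields $\E[\hat\ell\fint_{B_\rho}\Theta(h)]\to0$. Hence, for every fixed $\rho$,
\begin{equation}\label{back}
\E\int_{B_\rho}(\hat\ell-k)_+\to0,\qquad\E(\hat\ell-\ell_\rho)_+\to0,\qquad\E|\hat\ell-\ell_\rho|=o_\rho(1).
\end{equation}
The last relation uses $\E\ell_\rho=\K_\infty+o_\rho(1)$.

\step{Step 3. Conditional weak limits:}
Put $L=\lambda+\hat\ell$ and $\beta=\lambda/L\in[0,1]$. Let $\mathfrak m$ be a weak limit of the images of $P\ell\dd t$ under $t\mapsto(\tau,\beta)$. Its $\tau$-marginal is Lebesgue measure. If $F_n/\ell$ is locally uniformly integrable with respect to $\mathrm dx\dd\tau$, define $\wl F$ along a subsequence by
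\[
\E\int g(x,\tau,\beta)F_n\dd x\longrightarrow\iint g\,\wl F\dd x\dd\mathfrak m\qquad\text{for all }g\in C_c .
\]
Only countably many sequences will be needed. By \eqref{klam} and \eqref{back}, $L\le C\ell$ up to a term with vanishing mean. So we can define
\[
\sigma=\wl L,\qquad\kappa=\wl k,\qquad\kappa^\flat=\lim_{N\to\infty}\wl{\min\{k,NL\}}\le\kappa .
\]
Then $\K(\tau)$ is the average of $\kappa(\cdot,\tau,\beta)$ over $\beta$ with respect to the disintegration of $\mathfrak m$. It remains to show that $\kappa$ is zero or a profile, for $\mathfrak m$-a.a.\ $(\tau,\beta)$.

We use two rules. First, if $|F_n|\le Ck$ locally, then $F_n|Dv_n|^2$ has the limit $\wl FV$, where now $V=|Dv|^2$. This follows from \eqref{strong} by approximating $Dv$ by $\Xi$. Second, time derivatives of bounded quantities disappear in the limit. Indeed, $\E(|\dot\tau|+|\dot\beta|+|\dot L/L|)\to0$.

Apply \eqref{ren} to $\log(\eps+\min\{k/L,N\})$. With $\Psi=\int_0^{\min\{k,NL\}}s(s+\eps L)^{-1}\dd s$, we find that
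\[
\Delta\Psi+\frac{|\nabla\Psi|^2}{\min\{k,NL\}}+\frac{\lambda k}{k+\eps L}1_{\{k<NL\}}|Dv_n|^2
\]
is nonpositive in the limit. By \eqref{klam}, the coefficient of $|Dv_n|^2$ is locally at most $Ck$, and it differs from $\lambda=\beta L$ by at most $C\eps L+k/N$. Use convexity, and let $\eps\to0$ and $N\to\infty$. Together with \eqref{back} this gives
\begin{equation}\label{i}
-\Delta\kappa^\flat\ge\beta\sigma V+|\nabla\kappa^\flat|^2/\kappa^\flat,\qquad\kappa^\flat\ge(1-\beta)\sigma .
\end{equation}
By mollification and Fatou's lemma, $-\Delta(\kappa^\flat)^2\ge2\beta\sigma\kappa^\flat V$. With the Newton kernel $\mathcal N$, the Riesz representation yields
\begin{equation}\label{lower}
(\kappa^\flat)^2\ge(1-\beta)^2\sigma^2+2\beta\sigma\,\mathcal N*(\kappa^\flat V).
\end{equation}

\step{Step 4. The reverse inequality:}
Let $\eta$ be the normalized indicator function of a ball. For large $\rho$, let $\eta_\rho$ be that of the concentric ball of radius $\rho/2$. Put $\phi=\mathcal N*(\eta-\eta_\rho)$, so that $0\le\phi\le1_{B_\rho}\,\mathcal N*\eta$. Put $L_\rho=\lambda+\ell_\rho$, which is comparable to $\ell$ for fixed $\rho$, and $F=\int k\phi/L_\rho$. Up to negligible terms, the equation for $k$ gives
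\begin{equation}\label{ii}
\int\frac{k^2}{L_\rho}\eta\le-2\dot F+\int\frac{k^2}{L_\rho}\eta_\rho+\frac{2\lambda}{L_\rho}\int k|Dv_n|^2\phi+2F\,(\dot\ell_\rho/\ell_\rho)_- .
\end{equation}
Multiply by $1_{\{F<A\}}$ and by a nonnegative smooth function of $(\tau,\beta)$. Let $n\to\infty$ and then $A\to\infty$. We treat the four terms on the right in turn.

The first becomes the time derivative of $-2\min\{F,A\}$ and disappears. The second differs in mean from $\hat\ell^2/L=(1-\beta)^2L$ by $o_\rho(1)$. This follows from \eqref{flat}, \eqref{back} and the scaled $L^{9/4}$ bound. In the third,
\[
\lambda k/L_\rho\le\beta\min\{k,NL\}+k1_{\{k>NL_\rho\}}+o(1)\,k ,
\]
where, by \eqref{back}, $o(1)$ is bounded and tends to $0$ in $\tau$-measure. Letting $N\to\infty$, we see that its limit is at most $2\beta\int\kappa^\flat V\,\mathcal N*\eta$. In the fourth,
\[
F\le C\rho^2\Big(\fint_{B_\rho}(k/\ell_\rho)^2\Big)^{1/2},\qquad(\dot\ell_\rho/\ell_\rho)_-\le C\rho^{-2}\ell_\rho+e .
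\]
By the Cauchy--Schwarz inequality and \eqref{flat}, its mean is $o_\rho(1)$, uniformly in $A$.

On the left of \eqref{ii} we use $\kappa^2\le\wl{L_\rho}\,\wl{k^2/L_\rho}$. Altogether,
\[
\int\kappa^2\eta\le\wl{L_\rho}\Big((1-\beta)^2\sigma+2\beta\int\kappa^\flat V\,\mathcal N*\eta+e_\rho\Big),
\]
where $e_\rho\to0$ and $\wl{L_\rho}\to\sigma$ in $L^1(\mathfrak m)$ as $\rho\to\infty$. If $\sigma=0$, then $\kappa^\flat=0$ and thus $\kappa=0$. If $\sigma>0$, let $\eta$ run through the rational balls. We obtain
\[
\kappa^2\le(1-\beta)^2\sigma^2+2\beta\sigma\,\mathcal N*(\kappa^\flat V).
\]
Comparison with \eqref{lower} shows that $\kappa=\kappa^\flat$ and that equality holds. Together with \eqref{i}, this says that $\kappa$ is zero or a profile with parameter $\beta\sigma$. So the flow is quasi-static on $J$, and Proposition~\ref{pu} is proved.

\appendix
\section{Appendix. Continuation of smooth solutions}\label{sA}

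We prove Proposition~\ref{pc}. Constants may depend on the data and on the assumed H\"older bound for $u$.

\step{Step 1. Boundedness of $k$:}
Fix $t_0<T$, and let $M$ be the largest of $1$, $2\max k_0$ and $\max_{t\le t_0}\|k(t)\|_\infty$. Test the momentum equation as in \eqref{EI}, with $\phi_0$ scaled to a ball $B_r(x)$, $r\le1$. By \eqref{R},
\begin{equation}\label{mor}
\int_I\int_{B_r(x)}\mu|Du|^2\le Cr^{3+1/30}\qquad\text{if }I\subset[0,t_0],\ |I|\le r^2/M ,
\end{equation}
with $C$ independent of $M$. The function $z=(k-M/2)_+$ vanishes initially and satisfies
\[
\partial_tz+u\cdot\nabla z-\diver\big(\omega^{-1}\max\{k,M/2\}\nabla z\big)\le\nu_0\mu|Du|^2 .
\]
The diffusivity is comparable to $M$, and $u$ is bounded. By Aronson's estimate \cite{Aro}, the fundamental solution at time lag $s\le T$ is at most $C(Ms)^{-3/2}\exp(-|x-y|^2/CMs)$. Split Duhamel's formula into dyadic parabolic shells. Those of radius $r\le1$ contribute $Cr^{1/30}$ by \eqref{mor}. On the rest the periodized kernel is bounded, and \eqref{basic} applies. Thus $z\le C$, and $M$ is bounded independently of $t_0$.

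\step{Step 2. Higher regularity:}
The scalar equations are now uniformly parabolic. The De Giorgi--Nash theorem shows that $\omega$ is H\"older continuous up to $T$. The same holds for $k$, by \eqref{mor} and the H\"older estimate for the fundamental solution \cite{Aro}. Hence $\mu$ is H\"older continuous.

Freeze $\mu$ in the momentum equation by a partition of unity $\{\chi\}$, and note that $[\mathbb P\diver,\chi]$ is bounded on $L^s$. Maximal regularity for the heat equation on short time intervals then gives $\nabla u\in L^s(\mathbb T^3\times{]0,T[})$ for all $s<\infty$. By the scalar theory \cite{LSU}, $\nabla k$ and $\nabla\omega$ are H\"older continuous, and $k,\omega\in W^{2,1}_s$. The vorticity solves
\[
\partial_t\operatorname{curl}u-\tfrac{\nu_0}2\diver(\mu\nabla\operatorname{curl}u)=\diver F,\qquad|F|\le C(1+|\nabla u|).
\]
So $\nabla u$ is H\"older continuous and $\nabla^2u\in L^s$. Schauder estimates for $k$, $\omega$ and $\operatorname{curl}u$ now bound all second spatial derivatives up to time $T$. By the local theory recalled in Section~\ref{s2}, the solution extends beyond $T$. This proves Proposition~\ref{pc}, and with it Theorem~\ref{main}.

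\end{document}
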